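# Formal and analytic classification of singularities of integrable dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two real analytic integrable systems, Hamiltonian or not, which are formally isomorphic along a compact orbit of finite type are analytically isomorphic near this orbit, however degenerate it may be. The same holds for singular Lagrangian fibrations, and there the change of momentum coordinates converges automatically. Without a finiteness condition the first statement is false, because of small divisors.

**Résumé.** Deux systèmes intégrables analytiques réels formellement isomorphes le long d'une orbite compacte de type fini sont analytiquement isomorphes près de celle-ci. Il en va de même des fibrations lagrangiennes singulières. Sans hypothèse de finitude, de petits diviseurs mettent le premier énoncé en défaut.

**Version française abrégée**

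Considérons un système intégrable analytique $\mathcal S=(\mathbf X,\mathbf F)$ et une orbite compacte $O$. Supposons que le niveau complexe de $\mathbf F$ soit, près de $O$, réunion finie d'orbites, et que ses points réguliers s'accumulent sur $O$. Tout isomorphisme formel le long de $O$, de $\mathcal S$ vers un autre système analytique $\mathcal S'$, est alors approché à tout ordre par des isomorphismes analytiques (Théorème 1.2).

Dans le cas hamiltonien, si un symplectomorphisme formel $\hat\varphi$ vérifie $\mathbf F'\circ\hat\varphi=\hat\chi\circ\mathbf F$, où $\hat\chi$ est un difféomorphisme formel, alors $\hat\chi$ converge (Théorème 1.3). Le théorème de Vey correspond au cas quadratique non dégénéré. Enfin, il existe des germes de systèmes hamiltoniens intégrables qui sont isomorphes formellement sans l'être analytiquement (Théorème 1.5).

## 1. Introduction

An *analytic integrable system* $\mathcal S=(\mathbf X,\mathbf F)$ on a real analytic manifold $M$ of dimension $m=p+q$ consists of commuting analytic vector fields $X_1,\dots,X_p$ and common analytic first integrals $F_1,\dots,F_q$. Both $X_1\wedge\dots\wedge X_p$ and $d\mathbf F:=dF_1\wedge\dots\wedge dF_q$ are required to be nonzero on a dense set. We write $g^u$ for the time-one flow of $\sum u_iX_i$. By the *Hamiltonian case* we mean that $(M,\omega)$ is symplectic, $p=q=n$, and $X_i$ is the Hamiltonian field of $F_i$.

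An *isomorphism* from $\mathcal S$ to $\mathcal S'$ is a diffeomorphism $\varphi$ with $\varphi_*X_i=X_i'$ and $\mathbf F'\circ\varphi=\mathbf F$. In the Hamiltonian case it must also satisfy $\varphi^*\omega'=\omega$. A *formal isomorphism along* a compact orbit $O$ is a germ of $C^\infty$ diffeomorphism along $O$ which satisfies these identities up to terms flat along $O$. A formal isomorphism at a point is an invertible power series satisfying them.

For general vector fields, formal equivalence is much weaker than analytic equivalence. Integrability is known to remove part of this difference. Rüssmann [17] and Vey [18] proved that nondegenerate equilibria of integrable Hamiltonian systems have convergent normalizations. After Ito [13], Zung [19, 21] showed that every analytic integrable system has a convergent Poincaré–Dulac or Birkhoff normalization. In [20] he constructed a torus action near each compact orbit of finite type, and described the local automorphism group; see also Kudryavtseva [14].

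These results linearize a torus action. At a degenerate singularity this does not classify the system, and if all linear parts vanish it gives no information. The symplectic invariants of degenerate singularities are the subject of several problems in [7, §2]. They are understood in one degree of freedom [9, 10] and for parabolic orbits [6], and Garay [12] has proved a rigidity theorem for deformations. To our knowledge, it was not known in general whether there are analytic invariants which the Taylor series does not detect. We show that there are none under Zung's finite type condition, and that there are some without it.

Let $x\in M$, with $\mathbf F(x)=0$. Let $N$ be the zero level of the complexification of $\mathbf F$. Let $N^r\subset N$ be the set where $X_1,\dots,X_p$ have rank at most $r$. The following is the condition of [20], stated for germs.

**Definition 1.1.** The point $x$ is *of finite type* if $\dim_xN^r\le r$ for all $r$, and $x$ is a limit of points of $N$ where $X_1\wedge\dots\wedge X_p\ne0$ and $d\mathbf F\neq0$. An orbit is of finite type if its points are.

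By straightening $r$ independent fields, one sees that the components of $N^r\setminus N^{r-1}$ are then orbits of the local $\mathbb C^p$-action.

**Theorem 1.2.** *Let $\mathcal S,\mathcal S'$ be analytic integrable systems, and let $O$ be a compact orbit of $\mathcal S$ of finite type. Let $\hat\varphi$ be a formal isomorphism from $\mathcal S$ to $\mathcal S'$ along $O$. Then for every $k$ there is an analytic isomorphism, defined near $O$, with the same $k$-jet along $O$ as $\hat\varphi$.*

*The same holds for real or complex germs at a point of finite type. For Hamiltonian germs it is enough that $\dim N=n$.*

In particular, the analytic automorphism group studied in [20] is dense in the formal one.

In the Hamiltonian case one usually classifies the fibration rather than the particular functions $F_i$. A change of coordinates on the base is then a second unknown, and it might diverge. Our second result says that it never does.

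**Theorem 1.3.** *Let $\mathcal S,\mathcal S'$ be Hamiltonian, and let $O$ be a compact orbit of $\mathcal S$ of finite type, with $\mathbf F(O)=0$. Suppose that a formal symplectomorphism $\hat\varphi$ along $O$ and a formal diffeomorphism $\hat\chi$ of $(\mathbb R^n,0)$ satisfy*
$$\mathbf F'\circ\hat\varphi=\hat\chi\circ\mathbf F.$$
*Then $\hat\chi$ converges. Moreover, for every $k$ there is an analytic symplectomorphism $\varphi$ near $O$, with the same $k$-jet along $O$ as $\hat\varphi$, such that $\mathbf F'\circ\varphi=\hat\chi\circ\mathbf F$.*

Thus the formal, $C^\infty$ and analytic symplectic classifications of analytic singular Lagrangian fibrations coincide near compact orbits of finite type. When $\mathbf F$ is quadratic and nondegenerate, the formal Birkhoff normal form and Theorem 1.3 give Vey's theorem.

**Corollary 1.4.** *Let $H=h(\mathbf F)$ and $H'=h'(\mathbf F')$ be analytic Hamiltonians at equilibria of finite type of $\mathcal S$ and $\mathcal S'$. Suppose that their only formal first integrals are the series in $\mathbf F$ and in $\mathbf F'$ respectively. If $H$ and $H'$ are conjugate by a formal symplectomorphism, they are conjugate by an analytic one.*

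Some finiteness condition is necessary.

**Theorem 1.5.** *There exist two germs of real analytic integrable Hamiltonian systems which are formally isomorphic but not analytically isomorphic. The same is true over $\mathbb C$.*

For Theorem 1.2, we show in Section 2 that a formal primitive along the fibres can be replaced by a convergent one, and then use Moser's path method. For Theorem 1.3, we show in Section 3 that the fibres near $O$ carry $n$ independent periods, and in Section 4 that these periods force $\hat\chi$ to converge. Section 5 finds small divisors in Nagata's counterexample to Hilbert's fourteenth problem. The proofs are assembled in Section 6. Degenerate Poisson structures are not treated here.

## 2. Formal primitives and convergent primitives

We use two classical theorems. Below, $\mathfrak m$ denotes the maximal ideal.

**(A)** (Artin [2].) A formal solution of a system of analytic equations, over $\mathbb R$ or $\mathbb C$, agrees to any prescribed order with a convergent solution.

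**(G)** (Gabrielov [11]; see [4].) Let $Y$ be a reduced irreducible complex germ, and let $\Phi:(\mathbb C^l,0)\to Y$ be holomorphic of generic rank $\dim Y$. A formal function on $Y$ whose pull-back by $\Phi$ converges is itself convergent.

For $q=1$, statements like the next one are classical in relative cohomology; see [5, 8].

**Lemma 2.1.** *Let $\mathbf F:(\mathbb C^m,0)\to(\mathbb C^q,0)$ be holomorphic, with $0<q<m$ and $\dim\mathbf F^{-1}(0)=m-q$. Let $\beta$ be a holomorphic $1$-form and $\hat f$ a formal series such that $(d\hat f-\beta)\wedge d\mathbf F=0$. Then for every $k$ there is a convergent $f\equiv\hat f \bmod \mathfrak m^k$ with $(df-\beta)\wedge d\mathbf F=0$.*

*Proof.* Put $p=m-q$. Choose linear forms $t_1,\dots,t_p$ such that the map $(\mathbf F,t)$ is finite. Then $\mathbb C\{x\}$ is a finite extension of $A=\mathbb C\{c,t\}$, where $c=\mathbf F$. Let $L$ be a Galois closure of the extension of fraction fields, with group $\Gamma$. The integral closure $B$ of $A$ in $L$ is the local ring of a normal germ $Y$.

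The derivations $\partial_j=\partial/\partial t_j$ extend uniquely to $L$, and commute with $\Gamma$. They span the tangent spaces to the generic fibres of $\mathbf F$. So the equation to be solved reads $\partial_jf=\beta(\partial_j)$ for all $j$.

Let $\hat B$ be the completion of $B$. By faithful flatness, $\hat B\cap L=B$ inside $\hat B\otimes_BL$. The space
$$\mathcal E=\{u\in\hat B:\ \partial_ju\in L\text{ for all }j\}$$
is $\Gamma$-stable, and contains $B$ and $\hat f$. Call a prime divisor $E\subset Y$ *horizontal* if $\mathbf F|_E$ has generic rank $q$.

*Step 1: an element $u\in\mathcal E$ which vanishes on a horizontal divisor $E$ converges.*

At a generic point of $E$ the space $Y$ is smooth, and the fibre of $\mathbf F$ is smooth and transverse to $E$. The sheaf of vector fields on $Y$ which annihilate $\mathbf F$ is coherent. Hence one of its generators $V$ at $0$ is not tangent to $E$. Since $V$ is an $L$-linear combination of the $\partial_j$, we have $Vu\in\hat B\cap L=B$.

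Resolution of singularities gives a map $e:(\mathbb C^{m-1},0)\to(E,0)$ of generic rank $m-1$. The map $\Phi(w,\tau)=\exp(\tau V)(e(w))$ has generic rank $m$. The series $u\circ\Phi$ vanishes for $\tau=0$, and its $\tau$-derivative $(Vu)\circ\Phi$ converges. So $u\circ\Phi$ converges, and $u\in B$ by (G).

*Step 2: removal of the horizontal ramification.*

Let $\Gamma_0\subset\Gamma$ be the subgroup generated by the inertia groups of the horizontal divisors. If $\sigma$ fixes a horizontal divisor pointwise and $u\in\mathcal E$, then $\sigma u-u$ vanishes on that divisor, so it lies in $B$ by Step 1. Thus $\Gamma_0$ acts trivially on $\mathcal E/B$. The average $f_0$ of $\hat f$ over $\Gamma_0$ therefore differs from $\hat f$ by an element of $B$.

The covering $Y/\Gamma_0$ of the $(c,t)$-space is unramified along horizontal divisors. A non-horizontal irreducible hypersurface of the $(c,t)$-space is tangent to all the $\partial_j$, so it is a cylinder. By purity of the branch locus, the covering is unramified outside a set $\Delta\times\mathbb C^p$. Over the complement of this set it is pulled back from the $c$-space. By uniqueness of normal extensions, $Y/\Gamma_0=Z\times(\mathbb C^p,0)$, where $Z$ is a normal germ finite over the $c$-space.

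Now $f_0\in\hat{\mathcal O}_Z[[t]]$, and its $t$-derivatives lie in $\hat B\cap L$, so they converge. Integrating in $t$, we obtain
$$\hat f=u+\hat v,\qquad u\in B,\quad \hat v\in\hat{\mathcal O}_Z .$$

*Step 3: descent.*

Choose $v\in\mathcal O_Z$ with $v-\hat v\in\mathfrak m_A^k\hat B$. Since $\partial_jv=\partial_j\hat v=0$, the element $u+v$ solves the equation, and it agrees with $\hat f$ modulo $\mathfrak m_A^k\hat B$. Its average over the subgroup of $\Gamma$ fixing $\mathbb C\{x\}$ is the required $f$. $\square$

**Lemma 2.2.** *Suppose in addition that regular points of $\mathbf F$ in $\mathbf F^{-1}(0)$ accumulate at $0$. Then every formal $\hat K$ with $d\hat K\wedge d\mathbf F=0$ is an $\mathfrak m$-adic limit of convergent functions of $\mathbf F$.*

*Proof.* By Lemma 2.1 with $\beta=0$, it suffices to treat a function $K$ holomorphic on a neighbourhood $U$ of $0$. Take a regular point $y$ in the component of $\mathbf F^{-1}(0)\cap U$ through $0$. Near $y$ we have $K=\kappa\circ\mathbf F$, with $\kappa$ holomorphic at $0$. This identity continues analytically along the component to $0$. $\square$

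## 3. The existence of independent periods

In this section and the next, $\mathcal S$ is Hamiltonian, $O$ is a compact orbit of finite type, and $\mathbf F(O)=0$. We work in a complexification of $M$, with an analytic Hermitian metric. Let $\delta$ be the distance to $O$, and put $\rho=\delta^2$ and $T=\{\rho\le\varepsilon\}$.

We use the standard properties of bounded subanalytic sets [22]: curve selection, the Łojasiewicz inequality, Hardt's triviality theorem, and the uniform bound on the lengths of curves in a family.

For small $\varepsilon$, the function $\rho$ has no critical point along the orbits in $N\cap\{0<\rho\le\varepsilon\}$. Otherwise there would be an analytic arc of such points issuing from $O$, with $\rho>0$ off its origin. An initial segment would lie in a single set $N^r\setminus N^{r-1}$, hence in one orbit, and $\rho$ would be constant on it. We fix such an $\varepsilon$.

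Put $V_c=\mathbf F^{-1}(c)\cap T$. It is nonempty for small $c$, because $\mathbf F$ is equidimensional and hence open. On the compact set $\{x\in T: X_i\rho=0\text{ for all }i\}$, the equation $\mathbf F=0$ implies $\rho=0$. The Łojasiewicz inequality then gives $a\in(0,1]$ with the following property. For small regular values $c$, all critical points of $\rho$ on $V_c$ satisfy $\delta<|c|^a$. Consequently:

- the $V_c$ form a locally trivial fibration over the small regular values;
- $V_c$ deformation retracts onto $W_c=V_c\cap\{\delta\le|c|^a\}$.

Let $\theta_1,\dots,\theta_n$ be the closed $1$-forms on a regular $V_c$ which are dual to $X_1,\dots,X_n$. The key lemma is the following.

**Lemma 3.1.** *For all sufficiently small regular values $c$, the classes of $\theta_1,\dots,\theta_n$ in $H^1(V_c;\mathbb C)$ are linearly independent.*

*Proof.* Suppose not. Then there are regular values $c_j\to0$, unit vectors $\xi^j\to\xi$ in $\mathbb C^n$, and functions $h_j$ on $V_{c_j}$ with $dh_j=\sum_i\xi^j_i\theta_i$.

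Consider the orbits $Q$ of the local $\mathbb C^n$-action on $N\cap\operatorname{int}T$. There are at most countably many. If $\xi$ vanishes on the isotropy algebra of $Q$, it defines a closed holomorphic $1$-form $\theta_Q$ on $Q$, with $\theta_Q(X_i)=\xi_i$. Multiply $\xi$, $\xi^j$ and $h_j$ by a generic complex number of modulus one. We may then assume that

$(*)$ $\operatorname{Re}\xi\ne0$, and no nonzero period of any $\theta_Q$ is purely imaginary.

Let $y_j$ be a point where $\operatorname{Re}h_j$ attains its maximum on $V_{c_j}$. We may assume that $y_j\to y\in N\cap T$. Choose a small $u_0\in\mathbb C^n$ whose flow carries the points of $T$ near $y$ into $\operatorname{int}T$ without leaving $T$. This is possible because $\rho$ is not critical along the orbits at points of $N\cap\partial T$. Put $z=g^{u_0}y$, and let $Q$ be the orbit of $z$.

Let $u:[0,1]\to\mathbb C^n$ be a path from $0$ whose trajectory from $z$ stays in $\operatorname{int}T$. For large $j$, so does its trajectory from $g^{u_0}y_j$. The maximality of $\operatorname{Re}h_j(y_j)$ gives, in the limit,
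$$\operatorname{Re}\,\xi\cdot\big(u_0+u(1)\big)\le0 .$$

Taking paths in the isotropy algebra of $Q$, we see that $\xi$ vanishes on this algebra, so $\theta_Q$ is defined. Taking lifts of arbitrary paths in $Q$, we see that $\operatorname{Re}\int\theta_Q$ is bounded above on all paths from $z$. Hence the periods of $\theta_Q$ are purely imaginary, and they vanish by $(*)$. Therefore $\theta_Q=dh$, with $h$ holomorphic on $Q$ and $\operatorname{Re}h\le C$.

The minimum of $\rho$ on $\overline Q$ is attained at a point $w\in\operatorname{int}T$. There $\rho$ is critical along the orbit of $w$, so $w\in O$. The orbit $Q$ is a component of $(N^r\setminus N^{r-1})\cap\operatorname{int}T$ for some $r$. So there is a holomorphic disc $\gamma$ with $\gamma(0)=w$ and $\gamma(\zeta)\in Q$ for $\zeta\ne0$. Since $\operatorname{Re}(h\circ\gamma)$ is bounded above, the singularity of $h\circ\gamma$ at $0$ is removable. Let $h_0$ be its value there.

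For any *real* $u$, the trajectory $g^{tu}w$, $0\le t\le1$, stays in $O$. So the trajectory of $\gamma(\zeta)$ stays in $Q$ for small $\zeta\ne0$. Letting $\zeta\to0$, we obtain $\operatorname{Re}(h_0+\xi\cdot u)\le C$ for all $u\in\mathbb R^n$. This forces $\operatorname{Re}\xi=0$, contrary to $(*)$. $\square$

## 4. Periods and changes of momentum coordinates

**Lemma 4.1.** *Under the assumptions of Theorem 1.3, $\hat\chi$ converges.*

The idea of comparing action integrals through truncations of a formal map, at polynomially small distances, comes from [21].

*Proof. Step 1: truncations.*

The orbits $O$ and $O'=\hat\varphi(O)$ are isotropic. So $\omega$ and $\omega'$ have analytic primitives $\lambda,\lambda'$ near them, whose pull-backs to $O,O'$ vanish. We take $\varepsilon$ so small that $\lambda$ is holomorphic near $T$.

Let $\chi_k$ be the Taylor polynomial of $\hat\chi$ of degree $k$. To order $k$ along $O$, the map $\hat\varphi$ conjugates the flows of the analytic system $\chi_{k+1}\circ\mathbf F$ to those of $\mathbf F'$. These flows are transitive on $O$, so the $k$-jet of $\hat\varphi$ along $O$ is analytic. Choose an analytic map $\varphi_k$ with this $k$-jet, and complexify it. Then
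$$\mathbf F'\circ\varphi_k-\chi_k\circ\mathbf F=O(\delta^{k+1}),\qquad \varphi_k^*\lambda'-\lambda=(\text{exact})+O(\delta^k).\tag{1}$$
The second relation follows from the relative Poincaré lemma.

*Step 2: projection to nearby fibres.*

The critical values of $\mathbf F|_T$ form a subanalytic set of real dimension at most $2n-2$. The same bound holds for its tangent cone at $0$. So there is a unit vector $v$ such that $sv$ is a regular value for all small complex $s\neq0$. By the Łojasiewicz inequality, there is an integer $\nu\geq1$ such that the least singular value of the differential of $\mathbf F$ on $V_{sv}$ is at least $|s|^\nu$. Put $\mu=2\nu+1$.

Let $G$ be $\mathbf F$ or $\mathbf F'$. Let $y$ be a point where the least singular value of the differential of $G$ is at least $\mathrm{const}\cdot|s|^\nu$. Suppose that $|b-G(y)|=O(|s|^\mu)$. By the inverse function theorem, the small normal disc at $y$ to the level of $G$ meets $G^{-1}(b)$ in one point, at distance
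$$O\big(|s|^{-\nu}|b-G(y)|\big)=O(|s|^{\nu+1}).$$
We call this point the *projection* of $y$. It is continuous and subanalytic in $(y,b)$.

Two loops in $G^{-1}(b)$ which are $O(|s|^{\nu+1})$-close to one loop of such points $y$ are homotopic in $G^{-1}(b)$. To see this, project the geodesic homotopy between them.

*Step 3: two sections of a flat bundle.*

The spaces $H^1(V_{sv};\mathbb C)=H^1(W_{sv};\mathbb C)$ form a flat bundle $\mathcal H$ over a punctured disc. For $|w|\le1$, project $W_{sv}$ into $\mathbf F^{-1}(sv+s^\mu w)$. Let $I(s,w)\in\mathcal H_s$ be the pull-back of the class of $\lambda$, which is closed on this Lagrangian fibre.

Fix $l$ with $al>\mu$. By (1), the points of $\varphi_l(W_{sv})$ satisfy the conditions of Step 2 for $\mathbf F'$. For $z$ in a large fixed ball, project them into $\mathbf F'^{-1}(\chi_l(sv)+s^\mu z)$. Let $I'(s,z)\in\mathcal H_s$ be the pull-back of the class of $\lambda'$.

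Action integrals depend holomorphically on the value of the momentum map. So $I$ and $I'$ are holomorphic sections of $\mathcal H$. Mineur's formula for the derivatives of action integrals gives
$$\frac{\partial I}{\partial w_i}(s,0)=\pm s^\mu[\theta_i].\tag{2}$$

By Hardt's theorem, the punctured disc is a finite union of subanalytic cells, over each of which $H_1(W_{sv})$ is generated by finitely many continuous subanalytic families of loops. Call these *test loops*. We may take the cells compatible with a slit in the disc. Then the coordinates of a class in a flat frame over the slit disc are bounded by a constant times its values on the test loops.

Test loops, their images under a fixed $\varphi_k$, and their projections have uniformly bounded length. Thus $I$ and $I'$ are bounded in the flat frame. Multiplying that frame by a suitable matrix $s^R$ gives a single-valued frame. After a further multiplication by a power of $s$, the coordinates of $I$ and $I'$ in it become vector functions $J(s,w)$ and $J'(s,z)$ which are holomorphic at $s=0$.

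*Step 4: an analytic equation for $\hat\chi$.*

Define
$$\hat z(s,w)=s^{-\mu}\big(\hat\chi(sv+s^\mu w)-\chi_l(sv)\big).$$
Since $l>\mu$, this is a formal power series without constant term. For $k\ge l$, define the polynomial $z_k(s,w)$ in the same way, with $\chi_k$ in place of $\hat\chi$.

Let $\gamma$ be a test loop, and let $\gamma_w$ be its projection to $\mathbf F^{-1}(sv+s^\mu w)$. On $\gamma_w$ we have $\delta=O(|s|^a)$. By (1), projecting $\varphi_k(\gamma_w)$ to the fibre of $\mathbf F'$ over
$$\chi_k(sv+s^\mu w)=\chi_l(sv)+s^\mu z_k$$
moves it by $O(|s|^{ak-\nu})$. Call the resulting loop $\gamma'$. Stokes' formula, the length bounds and (1) give
$$\oint_{\gamma'}\lambda'=\oint_{\gamma_w}\lambda+O(|s|^{ak-\nu}).$$

The loop $\gamma'$ is $O(|s|^{\nu+1})$-close to $\varphi_l(\gamma)$. By Step 2, it is homotopic in its fibre to the loop which defines $I'(s,z_k)$ on $\gamma$. Hence
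$$J'(s,z_k(s,w))-J(s,w)=O(|s|^{ak-C})$$
uniformly for $|w|\le 1$, with $C$ independent of $k$. Letting $k\to\infty$, we obtain the formal identity
$$J'(s,\hat z(s,w))=J(s,w).\tag{3}$$

*Step 5: convergence.*

By (2) and Lemma 3.1, the matrix $\partial J/\partial w$ has generic rank $n$. By (3), some $n\times n$ minor of $(\partial J'/\partial z)(s,\hat z)$ is then a nonzero series, of order $e$ say.

By (A), equation (3) has a convergent solution $z\equiv\hat z\bmod\mathfrak m^{e+1}$. Subtracting the two equations gives $P\cdot(z-\hat z)=0$, where $P\equiv(\partial J'/\partial z)(s,\hat z)\bmod\mathfrak m^{e+1}$. The corresponding minor of $P$ is nonzero, so $z=\hat z$.

Thus $\hat\chi(sv+s^\mu w)$ converges. The map $(s,w)\mapsto sv+s^\mu w$ has generic rank $n$, so $\hat\chi$ converges by (G). $\square$

## 5. The existence of small divisors

The vector fields below are Nagata's [16], and we use the known description of their invariants by plane curves [15]. Small divisors attached to nearly torsion line bundles on an elliptic curve appear, in another setting, in Arnold [1].

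**Lemma 5.1.** *There are an integrable system $(\mathbf X,\mathbf F)$ on $\mathbb C^{18}$, with linear fields $X_j$ and polynomial $\mathbf F$, and a formal series $\hat f$, with the following property. All the series $b_j=X_j\hat f$ converge, but the equations $X_jf=b_j$ have no convergent solution.*

*Proof.* Let $P_1,\dots,P_9\in\mathbb C^3$ represent distinct points of a smooth plane cubic $C$, with $P_1,P_2,P_3$ the standard basis. In coordinates $x_1,\dots,x_9,y_1,\dots,y_9$, put $u=\sum_i(y_i/x_i)P_i\in\mathbb C^3$ and
$$X_j=x_j\partial_{y_j}-\sum_{i=1}^3(P_j)_i\,x_i\partial_{y_i}\quad(4\le j\le9),\qquad \mathbf F=(x_1,\dots,x_9,\ x_1\cdots x_9\,u).$$
This is an integrable system with $p=6$ and $q=12$.

Let $E_k$ be the space of polynomials which are homogeneous of degree $2k$ in each pair $(x_i,y_i)$, and of degree $3k$ in $y$. Give all spaces of polynomials the Hermitian norm in which the monomials are orthonormal. Let $D=(X_4,\dots,X_9)$.

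An element of $E_k$ annihilated by $D$ has the form $(x_1\cdots x_9)^{2k}R(u)$, where $R$ is a form of degree $3k$. The degree of $R(u)$ in $y_i/x_i$ is $3k-\operatorname{mult}_{P_i}R$. So $\ker D|_{E_k}$ is identified with the forms of degree $3k$ having multiplicity at least $k$ at the nine points. This space is $H^0(\mathcal O(k\tilde C))$ on the plane blown up at these points, where $\tilde C$ is the strict transform of $C$. It contains the element $R_k$ given by the $k$-th power of the equation of $C$.

Put $\mathcal L=\mathcal O_C(3)(-\sum P_i)$, a line bundle of degree zero. We have exact sequences
$$0\to\mathcal O((j-1)\tilde C)\to\mathcal O(j\tilde C)\to\mathcal L^j\to0 .$$
A nontrivial line bundle of degree zero on $C$ has no cohomology, and $H^1(\mathcal O)=0$ on the surface. Hence the kernel is $\mathbb CR_k$ for every $k$ if $\mathcal L$ has infinite order. It has dimension $2$ if $\mathcal L$ has order exactly $k$.

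Let $P_9$ vary in a small disc of $C$. Let $U_K$ be the set of its positions for which there are $k\ge K$ and a unit vector $f_k\in E_k$ with
$$f_k\perp R_k,\qquad\|Df_k\|<e^{-k^2}.$$
This set is open. It contains all positions where $\mathcal L$ has finite order at least $K$, so it is dense. By Baire's theorem we can choose $P_9$ in every $U_K$, with $\mathcal L$ of infinite order.

Put $\hat f=\sum e^{k^2/2}f_k$, summed over the resulting infinite set of integers $k$. Then $D\hat f$ converges. The operator $D$ preserves the degree in each pair $(x_i,y_i)$, and lowers the degree in $y$ by one. So the $E_k$-component of any solution of $Df=D\hat f$ lies in $e^{k^2/2}f_k+\mathbb CR_k$. This component has degree $18k$ and norm at least $e^{k^2/2}$. Hence $f$ diverges. $\square$

Lemma 5.1 also holds for a real system on $\mathbb R^{36}$. Take the real and imaginary parts of $X_j$ and $\mathbf F$, and the series $\operatorname{Re}\hat f$. A real analytic solution would give a holomorphic one, on setting the conjugate variables equal to zero.

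## 6. Proof of Theorems 1.2, 1.3 and 1.5

**Theorem 1.2 for Hamiltonian germs.** Assume that $\dim N=n$, and let $k\ge1$. By (A), there is an analytic $\psi\equiv\hat\varphi\bmod\mathfrak m^{k+1}$ with $\mathbf F'\circ\psi=\mathbf F$. Put $\omega_1=\psi^*\omega'$ and $\hat\alpha=\psi^{-1}\circ\hat\varphi$. The generic fibres of $\mathbf F$ are Lagrangian for both $\omega$ and $\omega_1$, and
$$\mathbf F\circ\hat\alpha=\mathbf F,\qquad\hat\alpha^*\omega_1=\omega .$$

Since $\hat\alpha\equiv\mathrm{id}\bmod\mathfrak m^{k+1}$, we can write $\hat\alpha=\exp\hat Y$. Here $\hat Y$ is a formal vector field with coefficients in $\mathfrak m^{k+1}$, and $\hat Y\mathbf F=0$. Then
$$\omega_1-\omega=d\hat\eta,\qquad\hat\eta=-\int_0^1(\exp t\hat Y)^*\,\iota_{\hat Y}\omega_1\,dt .$$
As $\hat Y$ is tangent to Lagrangian fibres, $\iota_{\hat Y}\omega_1\wedge d\mathbf F=0$. Therefore $\hat\eta\wedge d\mathbf F=0$.

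Let $\beta$ be a convergent primitive of $\omega_1-\omega$ with coefficients in $\mathfrak m^{k+1}$. Then $\beta-\hat\eta=d\hat f$ with $\hat f\in\mathfrak m^{k+2}$. Lemma 2.1 gives a convergent $f\in\mathfrak m^{k+2}$ such that $\eta=\beta-df$ vanishes on the generic fibres. In the real case we replace $f$ by its real part.

Now put $\omega_t=\omega+t\,d\eta$, and define $Y_t$ by $\iota_{Y_t}\omega_t=-\eta$. The generic fibres are Lagrangian for $\omega_t$, so $Y_t$ is tangent to them. Its coefficients lie in $\mathfrak m^{k+1}$. Its time-one flow $\alpha$ preserves $\mathbf F$, has the $k$-jet of the identity, and satisfies $\alpha^*\omega_1=\omega$. So $\psi\circ\alpha$ is the required isomorphism.

**Theorem 1.2 for non-Hamiltonian germs.** As in Ayoul–Zung [3], we pass to the Hamiltonian system $(\mathbf F,\langle\xi,X_1\rangle,\dots,\langle\xi,X_p\rangle)$ on $T^*M$. The part of its zero level over $N^r\setminus N^{r-1}$ has dimension at most $r+(m-r)=m$.

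The previous case therefore applies to the cotangent lift of $\hat\varphi$, and gives an analytic isomorphism $\Phi$ with the same $k$-jet. Put $\psi(x)=\operatorname{pr}\Phi(x,0)$. This map has the $k$-jet of $\hat\varphi$, and satisfies $\mathbf F'\circ\psi=\mathbf F$. The lifted fields are tangent to the zero section and project to the original ones, so $\psi_*X_i=X_i'$.

**Theorem 1.2 for compact orbits.** Take $x\in O$, and an analytic isomorphism $\psi$ at $x$ with the $k$-jet of $\hat\varphi$, where $k\ge1$. Formally at $x$ we have $\psi=\hat\varphi\circ\exp\hat Z$, where $\hat Z$ preserves $\mathcal S$.

We claim that every automorphism of the germ of $\mathcal S$ at $x$ preserves $\hat Z$. In the Hamiltonian case, $\hat Z$ is generated by a formal first integral. By Lemma 2.2 this integral is a limit of functions of $\mathbf F$, which proves the claim. In the other case we apply the same argument to the first integral $\langle\xi,\hat Z\rangle$ of the cotangent lift. Its zero level has regular points accumulating at $(x,0)$, by Definition 1.1.

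If $g^ux=x$, the germ of $g^u$ is such an automorphism, and $\hat\varphi\circ g^u=g'^u\circ\hat\varphi$. Hence $\psi\circ g^u=g'^u\circ\psi$. It follows that, for $u\in\mathbb R^p$, the germ $g'^u\circ\psi\circ g^{-u}$ depends only on the point $g^ux$. These germs fit together into an analytic isomorphism near $O$, with the $k$-jet of $\hat\varphi$ along $O$. $\square$

**Theorem 1.3 and Corollary 1.4.** By Lemma 4.1, the map $\hat\chi\circ\mathbf F$ defines an analytic integrable system. It has $O$ as an orbit of finite type, and $\hat\varphi$ is a formal isomorphism from it to $\mathcal S'$. Theorem 1.2 now gives Theorem 1.3.

In the corollary, a formal conjugacy $\hat\varphi$ carries $\mathbb R[[\mathbf F']]$ onto $\mathbb R[[\mathbf F]]$. So $\mathbf F'\circ\hat\varphi=\hat\chi\circ\mathbf F$ with $\hat\chi$ invertible. The analytic map $\varphi$ of Theorem 1.3 then satisfies $H'\circ\varphi=h'(\hat\chi\circ\mathbf F)=H$. $\square$

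**Theorem 1.5.** Take the system of Lemma 5.1, in its complex or its real version, and call its space $M$. Add one coordinate $t$, and put $H_j=\langle\xi,X_j\rangle$. On the cotangent bundle of the enlarged space, consider the two integrable systems
$$(\mathbf F,\ t,\ H_j)\qquad\text{and}\qquad(\mathbf F,\ t,\ H_j+tb_j).$$
The fibre translation by $-d(t\hat f)$ is a formal isomorphism from the first to the second.

Suppose that there is an analytic isomorphism. It preserves $t$, so by reduction it induces an analytic family of local symplectomorphisms $\Phi_t$ of $T^*M$ with
$$(H_j+tb_j)\circ\Phi_t=H_j .$$
Let $K$ be a Hamiltonian of the vector field $\dot\Phi_0\circ\Phi_0^{-1}$. Differentiating at $t=0$ gives $X_{H_j}K=\pm b_j$, with a sign independent of $j$. Restricting to the zero section, we obtain a convergent solution of $X_jf=b_j$. This contradicts Lemma 5.1. $\square$
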